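\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\hel}{Hel}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Eb}{\overline{\mathbb{E}}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CM}{\mathcal{C}(M,\mathbb{R})}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{Uniqueness of Global Viscosity Solutions\\ for Randomly Forced Non-Convex Hamiltonians}
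\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Hamilton-Jacobi equation $\partial_tu+H(t,x,\partial_xu)=\sum_k F_k(x)\delta(t-k)$ on a closed manifold, where the kicks $F_k$ are random, non-degenerate and as small as one wishes. Without kicks, there may be many global viscosity solutions, and convergence in large time may fail even for Tonelli Hamiltonians.

We prove that with kicks there is almost surely a single global solution up to constants, and that it attracts all solutions uniformly. This is the ``one force--one solution'' principle of E, Khanin, Mazel and Sinai. We obtain it in every dimension, for Hamiltonians with superlinear power growth, with no convexity and no assumption on the unforced dynamics. When the Fourier amplitudes of the kicks are bounded below by a power, the convergence has an algebraic rate. An example shows that the exponential rate known for the Burgers equation fails without convexity.

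The proof uses no minimizing curve. It applies to every sequence of monotone operators which commute with constants and have uniformly H\"older values. We deduce the uniqueness of the stationary measure for time-periodic Hamiltonians, and estimates for viscous equations which are uniform in the viscosity.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d$, and $dx$ is its normalized volume. The oscillation of $u\in\CM$ is $\osc u=\max u-\min u$. It is a norm on the quotient $\CM/\R$ by the constants. We start from the Hamilton-Jacobi equation
\begin{equation}\label{HJ}
\partial_tu+H(t,x,\partial_xu)=0 .
\end{equation}
A viscosity solution is \textit{global} if it is defined for all real times.

For an autonomous Tonelli Hamiltonian with zero critical value, A.~Fathi \cite{Fa} proved that every solution converges to a stationary one. For time-periodic Hamiltonians, convergence fails \cite{FM}. Solutions are still asymptotically periodic on the circle \cite{BR}, but not in general \cite{Ch2}. S.~Charfi \cite{Ch1} showed that the possible asymptotic states are exactly the global solutions, and represented all of them by means of a generalized Peierls barrier on the Mather set. Without convexity these objects are not available, and the classical convergence theorems require some substitute for strict convexity \cite{BS,BIM}.

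A random force is expected to reduce the set of global solutions to a single one. W.~E, K.~Khanin, A.~Mazel and Ya.~Sinai \cite{EKMS} proved this for $H=p^2/2$ on the circle. R.~Iturriaga and K.~Khanin \cite{IK} treated the convex case in higher dimension, for white and for kicked forces. For $H=|p|^2/2$ on the torus with suitable kicks, the convergence is exponential \cite{KZ,IKZ}, and the global solution is the limit of the viscous ones \cite{GIKP}. These works rest on the study of minimizing curves.

Two results allow some non-convexity. N.~Dirr and P.~Souganidis \cite{DS} obtain a unique global solution when the unforced equation already has a single attracting solution. A.~Debussche and J.~Vovelle \cite{DV} obtain a unique stationary measure for scalar conservation laws whose flux is genuinely nonlinear and at most quadratic. In both cases the solutions are brought together by the unforced equation, during long periods in which the noise is small. This mechanism is absent as soon as \eqref{HJ} has several global solutions modulo constants.

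In this paper we show that neither convexity nor such a mechanism is needed. The only properties of \eqref{HJ} that we use are those behind the identification of global and non-wandering solutions in \cite{Ch1}: the comparison principle and the regularizing effect.

\subsection{Main Results}

\begin{defi}\label{AdmDef}
A continuous Hamiltonian $H:\R\times T^*M\to\R$ is \textit{admissible} in each of the following two cases.
\begin{enumerate}
\item There are $q>1$ and $A\geq1$ such that
\begin{equation}\label{Growth}
A^{-1}|p|^q-A\leq H(t,x,p)\leq A|p|^q+A ,
\end{equation}
and on every bounded time interval $|H(t,x,p)-H(s,x,p)|\leq B|t-s|(1+|p|^q)$ for some $B$.
\item $H$ is $1$-periodic in time and Tonelli, that is, of class $C^2$, superlinear, with $\partial_{pp}H>0$ and with a complete flow.
\end{enumerate}
\end{defi}

In the first case, $H$ need not be convex in $p$, nor periodic or recurrent in $t$. We denote by $\T^{s,t}$ the solution operator of \eqref{HJ} on $\CM$, and we set $\T_k=\T^{k,k+1}$.

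Let $(F_k)_{k\in\Z}$ be independent copies of a random element $F$ of $\CM$. We consider
\begin{equation}\label{KHJ}
\partial_tu+H(t,x,\partial_xu)=\sum_{k\in\Z}F_k(x)\,\delta(t-k),
\end{equation}
which means that $u(t,\cdot)=\T^{k,t}\big(u(k,\cdot)+F_k\big)$ for $k<t\leq k+1$.

We write $\hel(X,Y)=\big(\int(\sqrt{dP}-\sqrt{dQ})^2\big)^{1/2}$ for the Hellinger distance between the laws $P$ and $Q$ of two random variables $X$ and $Y$.

\begin{defi}\label{KickDef}
\begin{enumerate}
\item The kicks are \textit{non-degenerate} if there are a dense linear subspace $\HH$ of $\CM$ and a norm $\|\cdot\|_\HH$ on it such that
\begin{equation}\label{NonDeg}
\hel(F+\phi,F)\leq\|\phi\|_\HH\qquad\text{for all }\phi\in\HH .
\end{equation}
\item They are moreover \textit{of finite order} if there are $C,s>0$ with the following property. For every $1$-Lipschitz $u$ and every $\eta\in(0,1]$, some $\phi\in\HH$ satisfies $\osc(u-\phi)\leq\eta$ and $\|\phi\|_\HH\leq C\eta^{-s}$.
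\end{enumerate}
\end{defi}

The basic examples are Fourier series with independent coefficients (Proposition \ref{Fourier}). They may be Gaussian, but they may also be bounded, and arbitrarily small in any given $C^r$ norm.

\begin{theo}\label{Unique}
Let $H$ be admissible and let the kicks be non-degenerate. Almost surely:
\begin{enumerate}
\item Equation \eqref{KHJ} has a global solution $u^*$, and its global solutions are exactly the maps $u^*+c$ with $c\in\R$.
\item For every $k\in\Z$, one can assign a constant $c(u)$ to each solution $u$ on $[k,+\infty)$ so that
\begin{equation}\label{Attraction}
\lim_{t\to+\infty}\ \sup_u\ \|u(t,\cdot)-u^*(t,\cdot)-c(u)\|_\infty=0 .
\end{equation}
\end{enumerate}
\end{theo}

To measure the speed of convergence, set $\Phi^{k,k}u=u$, $\Phi^{k,n+1}u=\T_n(\Phi^{k,n}u+F_n)$ and
\begin{equation}\label{DDef}
D^{k,n}=\sup_{u,v\in\CM}\osc\big(\Phi^{k,n}u-\Phi^{k,n}v\big).
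\end{equation}

\begin{theo}\label{Rate}
If in addition the kicks are of finite order, there are $\gamma,C>0$ such that for all $k\in\Z$ and $N\geq1$,
\begin{equation}\label{RateFormula}
\Prob\big(D^{k,k+N}>N^{-\gamma}\big)\leq Ce^{-\sqrt N/C}.
\end{equation}
In particular, the supremum in \eqref{Attraction} is almost surely $O(t^{-\gamma})$. In the first case of Definition \ref{AdmDef}, $\gamma$ and $C$ depend on $H$ only through $q$ and $A$.
\end{theo}

Our exponent $\gamma$ is small. However, an algebraic rate is the most that can hold in this generality.

\begin{theo}\label{Slow}
On the circle $\R/40\Z$, there is a $1$-periodic admissible Hamiltonian with $q=2$ and the following property. If the kicks are non-degenerate, $1$-Lipschitz and bounded by $1/4$, then for some $C>0$,
\[
\Prob\big(D^{0,N}<\varepsilon\big)\leq CN\varepsilon\qquad\text{for all }N\geq1,\ \varepsilon\in(0,1].
\]
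Hence $\gamma\leq1$ in \eqref{RateFormula}, and almost surely $D^{0,N}\geq N^{-3}$ for all large $N$.
\end{theo}

Theorems \ref{Unique} and \ref{Rate} come from a statement in which no equation appears. Fix $\kappa>0$ and $\beta\in(0,1]$, and let
\[
\K=\big\{u\in\CM\;\big|\;|u(x)-u(y)|\leq\kappa\,d(x,y)^\beta\text{ for all }x,y\big\}.
\]

\begin{defi}
A map $\T:\CM\to\K$ is a \textit{regularizing operator} if $u\leq v$ implies $\T u\leq\T v$, and if $\T(u+c)=\T u+c$ for every constant $c$.
\end{defi}

\begin{theo}\label{Synchro}
Let $(\T_k)_{k\in\Z}$ be any sequence of regularizing operators with values in $\K$, and define $D^{k,n}$ by \eqref{DDef}. If the kicks are non-degenerate, then for every $\varepsilon>0$ there is $C_\varepsilon$ such that
\[
\Prob\big(D^{k,k+N}>\varepsilon\big)\leq C_\varepsilon e^{-N/C_\varepsilon}\qquad\text{for all }k\in\Z,\ N\geq1 .
\]
If they are of finite order, then \eqref{RateFormula} holds. The constants depend only on $M$, $\kappa$, $\beta$ and the law of $F$.
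\end{theo}

Synchronization by noise is known for order-preserving systems which converge in law \cite{FGS}. That theory does not apply here, because convergence in law only holds modulo constants, where no order is left.

The idea of our proof is the following. Consider the expected mean value of a solution at a distant time, as a function of its present state. Its derivative is a probability measure $\mu$ on $M$, which plays the role of a Mather measure. A martingale argument shows that at most times, $\mu$ is nearly the same for different solutions. The comparison principle then shows that the midpoint of two solutions nearly remains their midpoint in $L^2(\mu)$. But these three solutions end up with nearly the same law modulo constants. Since the variance is strictly convex, their differences must be nearly constant $\mu$-almost everywhere. A last step, which replaces the uniqueness theorem on the Mather set, extends this to all of $M$.

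We give two applications.

\begin{cor}\label{Stationary}
Let $H$ be admissible and $1$-periodic in time, and let the kicks be non-degenerate. The Markov chain $u(n,\cdot)$ on $\CM/\R$ has a unique stationary measure $\pi$. If the kicks are of finite order, then
\[
\Big|\E\,G(\Phi^{0,N}u)-\int G\,d\pi\Big|\leq CN^{-\gamma}
\]
for every $u\in\CM$ and every $G$ which is $1$-Lipschitz for the oscillation.
\end{cor}

\begin{cor}\label{Viscous}
On the flat torus, let $H=H_0(p)+V(t,x)$ be as in the first case of Definition \ref{AdmDef}, with $q>2$. Theorems \ref{Unique} and \ref{Rate} hold for
\[
\partial_tu-\nu\Delta u+H(t,x,\partial_xu)=\sum_kF_k(x)\,\delta(t-k),
\]
with constants independent of $\nu\in[0,1]$. The global solutions $u_\nu^*$ satisfy $\E\osc\big(u^*_\nu(n,\cdot)-u^*_0(n,\cdot)\big)\to0$ as $\nu\to0$, for every $n\in\Z$.
\end{cor}

Two restrictions should be noted. We do not treat forces which are white in time. Also, our kicks excite infinitely many modes, whereas finitely many are enough in \cite{EKMS,IK}. For Theorem \ref{Synchro}, this second restriction is necessary (Remark \ref{FiniteModes}).

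\subsection{Structure of the Article}

Section \ref{SectionTools} collects what we need on viscosity solutions and on the kicks. In Section \ref{SectionAction}, we show that the law of a solution forgets the initial datum, and we construct the measures $\mu$. Section \ref{SectionSynchro} contains the proof of Theorem \ref{Synchro}. The other statements are proved in Section \ref{SectionApplications}.

\section{Preliminary Tools and Properties}\label{SectionTools}

\subsection{Regularizing Operators}

Set $R=\max\big(1,\kappa(\diam M)^\beta\big)$, so that $\osc u\leq R$ on $\K$. The set $\K$ is convex. It is stable under maxima, under minima, and under composition with $1$-Lipschitz maps of $\R$. In particular, $(u-v)/2\in\K$ for $u,v\in\K$. The quotient $\K/\R$ is compact.

The maps $\Phi^{k,n}$ are monotone and commute with constants. Hence
\begin{equation}\label{MaxPrinciple}
\min(u-v)\leq\Phi^{k,n}u-\Phi^{k,n}v\leq\max(u-v).
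\end{equation}
Thus they are non-expanding for $\|\cdot\|_\infty$ and for $\osc$. For $n>k$ we have $D^{k,n}\leq2R$, and $D^{k,n}$ does not increase when $n$ increases or when $k$ decreases.

\subsection{Existence and Regularity of Viscosity Solutions}

The next proposition is known. The H\"older estimate is due to P.~Cannarsa and P.~Cardaliaguet \cite{CC} in $\R^d$. We include a short proof which is valid on $M$.

\begin{prop}\label{Regularity}
If $H$ is admissible, the $\T_k$ are regularizing operators with values in a common set $\K$. In the first case of Definition \ref{AdmDef}, $\kappa$ and $\beta$ depend only on $M$, $q$ and $A$.
\end{prop}

\begin{proof}
In the Tonelli case, $\T_k$ is the Lax-Oleinik operator, whose values are equi-Lipschitz \cite[Section 2.3]{Ch1}. We consider the first case.

\textit{Well-posedness.} For a continuous Hamiltonian, a subsolution and a supersolution can be compared as soon as one of them is Lipschitz. For an autonomous coercive Hamiltonian $G$, Lipschitz data give Lipschitz solutions, and a viscosity inequality $G(x,\partial_xu)\leq e$ is preserved in time (see \cite{Ba}).

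Freeze the time in $H$ on consecutive intervals of length $\tau$. At each change of interval, a bound $e\geq0$ becomes $e+C\tau(1+e)$. The approximate solutions are therefore equi-Lipschitz on bounded time intervals, and a subsequence converges to a Lipschitz solution of \eqref{HJ}. By comparison, $\T^{s,t}$ extends to $\CM$, gives the unique continuous solution, is monotone and commutes with constants.

\textit{H\"older estimate.} We may take $k=0$. Let $u$ be a solution plus the function $At$. Set $r=q/(q-1)$ and $E_\tau(x,y)=d(x,y)^r/\tau^{r-1}$. Comparison with the Hopf-Lax formulas for the two sides of \eqref{Growth} gives $a,b>0$ such that, for $0<\tau\leq t\leq1$,
\begin{equation}\label{HopfLax}
\min_y\{u(t-\tau,y)+2aE_\tau(x,y)\}\leq u(t,x)\leq\min_y\{u(t-\tau,y)+bE_\tau(x,y)\}+2A\tau .
\end{equation}
Fix $x$ and let
\[
\omega(\tau)=u(1,x)-\min_y\{u(1-\tau,y)+aE_\tau(x,y)\}.
\]
By \eqref{HopfLax}, $\omega\geq0$ and $\omega(1)\leq C$. Since $(d_1+d_2)^r\leq C_rd_1^r+\frac32d_2^r$, we can fix $\lambda\in(0,1)$ such that for all $y_1,y_2$,
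\[
E_\tau(x,y_2)\leq\tfrac34E_{\lambda\tau}(x,y_1)+\tfrac32E_{(1-\lambda)\tau}(y_1,y_2).
\]
Let $y_1$ realize the minimum in $\omega(\lambda\tau)$. Let $y_2$ realize the left-hand side of \eqref{HopfLax} at the point $(1-\lambda\tau,y_1)$, with the time step $(1-\lambda)\tau$. With $E=E_\tau(x,y_2)$, we get
\[
\omega(\lambda\tau)+\tfrac43aE\leq u(1,x)-u(1-\tau,y_2)\leq bE+2A\tau .
\]
The middle term is at most $\omega(\tau)+aE$. Therefore
\[
\omega(\tau)\geq\omega(\lambda\tau)+\tfrac13aE\geq\big(1+\tfrac{a}{3b}\big)\omega(\lambda\tau)-C\tau .
\]
By iteration, there is $\beta\in(0,1)$ such that $\omega(\tau)\leq C\tau^\beta$ for all $\tau=\lambda^i$, $i\geq0$.

For such a $\tau$, let $y$ realize the left-hand side of \eqref{HopfLax} at $(1,x)$. Then $u(1-\tau,y)\leq u(1,x)$ and $aE_\tau(x,y)\leq\omega(\tau)$. The right-hand side of \eqref{HopfLax} at $(1,x')$ gives
\[
u(1,x')\leq u(1,x)+C\big(\tau^\beta+d(x,x')^r\tau^{1-r}\big).
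\]
We conclude by taking $\tau$ comparable to $d(x,x')$.
\end{proof}

\subsection{Non-Degenerate Kicks}

\begin{prop}\label{Fourier}
Let $(e_j)_{j\geq1}$ be an orthonormal basis of eigenfunctions of the Laplacian, ordered by increasing eigenvalues. Let the $\xi_j$ be independent, with a common density $f$ such that $\sqrt f\in H^1(\R)$. Suppose that $F=\sum_jb_j\xi_je_j$ converges uniformly almost surely, with all $b_j\neq0$. Then the kicks are non-degenerate. They are of finite order if $|b_j|\geq cj^{-s}$ for some $c,s>0$.
\end{prop}

\begin{proof}
Let $I=\|(\sqrt f)'\|_{L^2}$, so that $\hel(\xi_j+t,\xi_j)\leq I|t|$. The square of the Hellinger distance is subadditive over products. Hence \eqref{NonDeg} holds with
\[
\|\phi\|_\HH^2=I^2\sum_j b_j^{-2}\langle\phi,e_j\rangle^2
\]
on the dense space of continuous maps for which this sum is finite.

If $u$ is $1$-Lipschitz with zero mean, then $\phi=e^{t\Delta}u$ satisfies $\|\phi-u\|_\infty\leq C\sqrt t$ for $t\leq1$. If $|b_j|\geq cj^{-s}$, Weyl's law gives $\|\phi\|_\HH^2\leq Ct^{-sd}$.
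\end{proof}

From now on the kicks are non-degenerate. We use two properties of the Hellinger distance. The first one follows from the Cauchy-Schwarz inequality: for bounded measurable $g$,
\begin{equation}\label{CS}
|\E g(X)-\E g(Y)|\leq\hel(X,Y)\Big(\sqrt{\E g(X)^2}+\sqrt{\E g(Y)^2}\Big).
\end{equation}

\begin{lem}\label{Chain}
For $0\leq i<m$, let $\psi_i$ be a measurable function of $F_0,\dots,F_{i-1}$ which takes finitely many values in $\HH$, all of norm at most $b$. Then
\[
\hel\big((F_i+\psi_i)_{i<m},(F_i)_{i<m}\big)\leq b\sqrt m .
\]
\end{lem}

\begin{proof}
We may assume that $b^2\leq2$. The kicks can be recovered one after the other from the shifted kicks. So the law of $F_i+\psi_i$, given the previous shifted kicks, is a translate of the law of $F$. The affinity $\int\sqrt{dP\,dQ}=1-\frac12\hel^2$ of these two laws is at least $1-b^2/2$. We integrate the variables from the last to the first. The affinity of the joint laws is then at least $(1-b^2/2)^m\geq1-mb^2/2$.
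\end{proof}

All our estimates will be expressed with one modulus. For $\Lambda,x\geq0$, set
\begin{equation}\label{RhoDef}
\eta(\Lambda)=\sup_{u\in\K}\ \inf_{\|\phi\|_\HH\leq\Lambda}\osc(u-\phi),\qquad
\rho(x)=\sqrt x+\inf_{\Lambda\geq0}\{\eta(\Lambda)+\Lambda x\}.
\end{equation}

\begin{lem}\label{RhoLemma}
The map $\rho$ is concave and non-decreasing, and $\rho(x)\to0$ as $x\to0$. Moreover
\[
\sqrt x\leq\rho(x)\leq\sqrt x+R\qquad\text{and}\qquad\rho(\lambda x)\leq\lambda\rho(x)\quad\text{for }\lambda\geq1 .
\]
For kicks of finite order, there is $\theta\in(0,1/2]$ such that $\rho(x)=O(x^\theta)$ on bounded sets.
\end{lem}

\begin{proof}
We have $\eta(0)\leq R$. We also have $\eta(\Lambda)\to0$ as $\Lambda\to\infty$, because $\HH$ is dense and $\K/\R$ is compact. The first assertions follow. By inf-convolution, every $u\in\K$ is within $\varepsilon$ of a $C\varepsilon^{1-1/\beta}$-Lipschitz map. So for kicks of finite order, $\eta(\Lambda)$ is bounded by a negative power of $\Lambda$. It remains to take $\Lambda=x^{-1/2}$.
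\end{proof}

\section{Action of the Kicks on the Solutions}\label{SectionAction}

In this section and the next one, $(\T_k)$ is as in Theorem \ref{Synchro}. Until the end of Subsection \ref{SectionTwo}, the letter $C$ denotes constants which depend only on $R$. Let $\mathcal F_k$ be the $\sigma$-algebra generated by the $F_i$ with $i<k$. A \textit{solution issued at time $k$} is a sequence $y_j=\Phi^{k,j}y_k$, $j\geq k$, where $y_k$ is an $\mathcal F_k$-measurable element of $\K$.

\subsection{Loss of Memory in Law}

We first compare the laws of two solutions. We steer one towards the other by a small shift of the noise, as is usual in asymptotic coupling arguments (see \cite{HMS}).

\begin{prop}\label{Law}
Let $\Psi:\K\to\R$ satisfy $|\Psi(u)-\Psi(v)|\leq\rho(\osc(u-v))$. For $u,v\in\K$ and $j-k\geq m\geq1$,
\[
\big|\E\Psi(\Phi^{k,j}u)-\E\Psi(\Phi^{k,j}v)\big|\leq C\rho\big(\rho(m^{-1/4})\big).
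\]
\end{prop}

\begin{proof}
We may assume that $k=0$, $j=m$ and $\Psi(0)=0$, so that $|\Psi|\leq C$. Set $x=m^{-1/4}$, $\delta=\rho(x)$ and $\lambda=x^3$. Choose $\Lambda$ with $\eta(\Lambda)+\Lambda x<\delta$. By compactness, there is a finite set of maps $\phi\in\HH$ with $\|\phi\|_\HH\leq2\delta/x$ such that every difference of two elements of $\K$ is within oscillation $2\delta$ of one of them.

Let $v_i=\Phi^{0,i}v$. Define $\tilde u_0=u$ and
\[
\tilde u_{i+1}=\T_i(\tilde u_i+F_i+\lambda\phi_i),
\]
where $\phi_i$ is the first element of the finite set such that $\osc(v_i-\tilde u_i-\phi_i)\leq2\delta$. By non-expansiveness,
\[
\osc(v_{i+1}-\tilde u_{i+1})\leq\osc(v_i-\tilde u_i-\lambda\phi_i)\leq(1-\lambda)\osc(v_i-\tilde u_i)+2\lambda\delta .
\]
Hence $\osc(v_m-\tilde u_m)\leq2Re^{-1/x}+2\delta\leq C\delta$, and $|\Psi(v_m)-\Psi(\tilde u_m)|\leq C\rho(\delta)$.

Now $\tilde u_m$ is $\Phi^{0,m}u$ computed with the kicks $F_i+\lambda\phi_i$. By Lemma \ref{Chain}, these are within Hellinger distance $2\lambda\delta\sqrt m/x=2\delta$ of the true kicks. So \eqref{CS} gives
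\[
|\E\Psi(\tilde u_m)-\E\Psi(\Phi^{0,m}u)|\leq C\delta\leq C\rho(\delta).\qedhere
\]
\end{proof}

\subsection{The Mean Height and its Derivative}\label{SectionHeight}

Fix a final time $n\geq1$.

\begin{defi}
\begin{enumerate}
\item For $0\leq k\leq n$, the \textit{mean height} of $u\in\CM$ is
\[
\ell_k(u)=\E\int_M\big(\Phi^{k,n}u-\Phi^{k,n}0\big)\,dx .
\]
\item For $k<n$, we denote by $\sigma_k(u,v)$ the standard deviation of
\[
g_{u,v}(F)=\ell_{k+1}\big(\T_k(u+F)\big)-\ell_{k+1}\big(\T_k(v+F)\big).
\]
\item For probability measures $\mu,\mu'$ on $M$, we write $\mu(f)=\int f\,d\mu$ and $\|\mu-\mu'\|_*=\sup_{f\in\K}|\mu(f)-\mu'(f)|$.
\end{enumerate}
\end{defi}

The functional $\ell_k$ is deterministic and monotone, and $\ell_k(u+c)=\ell_k(u)+c$. In particular it is $1$-Lipschitz. By \eqref{MaxPrinciple} and the independence of the kicks,
\begin{equation}\label{gProp}
\min(u-v)\leq g_{u,v}\leq\max(u-v),\qquad\E g_{u,v}(F)=\ell_k(u)-\ell_k(v).
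\end{equation}

\begin{prop}\label{Derivative}
Let $0\leq k<n$.
\begin{enumerate}
\item For every $u\in\CM$, there is a probability measure $\mu_k^u$ on $M$ such that
\[
\frac{d}{dt}\Big|_{t=0}\ell_k(u+tf)=\mu_k^u(f)\qquad\text{for all }f\in\CM .
\]
\item For all $u$ and $v$,
\begin{equation}\label{CramerRao}
\|\mu_k^u-\mu_k^v\|_*\leq2\rho\big(\sigma_k(u,v)\big)\leq2\rho\big(\osc(u-v)\big).
\end{equation}
\item If $u,v\in\K$ satisfy $v\leq u\leq v+2R$, and if $e=\ell_k(u)-\ell_k(v)$, then
\begin{equation}\label{Ordered}
\|\mu_k^u-\mu_k^v\|_*+\mu_k^u(u-v)+\mu_k^v(u-v)\leq C\rho(\sqrt e).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
We drop the index $k$. Let $\phi\in\HH$ and $\bar g=g_{u,v}-\E g_{u,v}(F)$. Since $g_{u+\phi,v+\phi}(F)=g_{u,v}(F+\phi)$, the inequalities \eqref{NonDeg} and \eqref{CS} give
\begin{equation}\label{SecondDiff}
|\ell(u+\phi)-\ell(v+\phi)-\ell(u)+\ell(v)|\leq\|\phi\|_\HH\Big(\sigma(u,v)+\sqrt{\E\bar g(F+\phi)^2}\Big).
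\end{equation}

\textit{1.} We have $|\bar g|\leq\osc(u-v)$. Applying \eqref{SecondDiff} to the pair $(u+\psi,u)$, we get
\[
|\ell(u+\phi+\psi)-\ell(u+\phi)-\ell(u+\psi)+\ell(u)|\leq2\|\phi\|_\HH\osc\psi .
\]
So for $\phi\in\HH$, the map $t\mapsto\ell(u+t\phi)$ has a bounded second derivative in the sense of distributions, and it is of class $C^1$. The same inequality, applied to $t\phi$ and $t\psi$, shows that its derivative at $0$ is additive in $\phi$. As $\ell$ is $1$-Lipschitz and $\HH$ is dense, the derivative exists in every direction $f\in\CM$ and is linear in $f$. It is non-negative for $f\geq0$, and it equals $1$ for $f=1$. Hence it is a probability measure.

\textit{2.} Replace $\phi$ by $t\phi$ in \eqref{SecondDiff}, divide by $t$ and let $t\to0$. Since $\bar g$ is bounded and continuous, we obtain the Cram\'er-Rao inequality
\[
|\mu^u(\phi)-\mu^v(\phi)|\leq2\|\phi\|_\HH\,\sigma(u,v).
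\]
For $f\in\K$, it follows that $|\mu^u(f)-\mu^v(f)|\leq\osc(f-\phi)+2\|\phi\|_\HH\,\sigma(u,v)$. We conclude by \eqref{RhoDef} and \eqref{gProp}.

\textit{3.} Let $y\leq y'$ be two points of the segment $[v,u]$. Then $0\leq g_{y',y}\leq2R$, and the expectation of $g_{y',y}(F)$ is at most $e$. So $\sigma(y',y)^2\leq2Re$, and $\|\mu^{y'}-\mu^y\|_*\leq C\rho(\sqrt e)$ by \eqref{CramerRao}. By the mean value theorem, some point $y$ of the segment satisfies $\mu^y(u-v)=e$. Since $(u-v)/2\in\K$ and $e\leq C\rho(\sqrt e)$, the result follows.
\end{proof}

\begin{rem}
For a Tonelli Hamiltonian, one may think of $\mu_k^u$ as the law of the starting point of a calibrated curve which ends at a random point at time $n$. In general, it is an averaged analogue of the adjoint solutions of L.~C.~Evans \cite{Ev}.
\end{rem}

The next proposition says that at most times, this measure hardly depends on the solution.

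\begin{prop}\label{Martingale}
Let $y_j$ and $y'_j$ be two solutions issued at time $k$, with $\|y_k-y_k'\|_\infty$ bounded. Then $\big(\ell_j(y_j)-\ell_j(y'_j)\big)_{k\leq j\leq n}$ is a martingale. For every set $J$ of $m$ integers in $[k,n)$,
\[
\frac1m\sum_{j\in J}\E\big\|\mu_j^{y_j}-\mu_j^{y'_j}\big\|_*\leq C\rho(m^{-1/2}).
\]
\end{prop}

\begin{proof}
By \eqref{gProp}, the sequence is an $(\mathcal F_j)$-martingale, and its increments have conditional variances $\sigma_j(y_j,y_j')^2$. By \eqref{MaxPrinciple}, it stays within $2R$ of its initial value. Hence
\[
\sum_{j=k}^{n-1}\E\,\sigma_j(y_j,y'_j)^2\leq4R^2 .
\]
We conclude by \eqref{CramerRao} and Jensen's inequality for the concave map $x\mapsto\rho(\sqrt x)$.
\end{proof}

\section{The Synchronization Theorem}\label{SectionSynchro}

\subsection{Synchronization of Two Solutions}\label{SectionTwo}

The following proposition is the core of the paper.

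\begin{prop}\label{Two}
Let $m\geq1$ and $n=2m^2$. For all $u_0,v_0\in\K$,
\[
\E\ \min_{c\in\R}\int_M\big|\Phi^{0,n}v_0-\Phi^{0,n}u_0-c\big|\,dx\leq C\sqrt{\rho(\delta)},\qquad\text{where }\delta=\rho(m^{-1/4}).
\]
\end{prop}

\begin{proof}
We use the objects of Subsection \ref{SectionHeight} with the final time $n$. Set
\[
u_j=\Phi^{0,j}u_0,\qquad v_j=\Phi^{0,j}v_0,\qquad w_j=v_j-u_j,\qquad\mu_j=\mu_j^{u_j}.
\]
After adding a constant to $v_0$, we have $|w_j|\leq R$ for all $j$. We also define the following elements of $\K$, for $c\in\R$:
\[
\overline u_j^c=\max(u_j+c,v_j),\qquad\underline u_j^c=\min(u_j+c,v_j),\qquad z_j=\tfrac12(u_j+v_j).
\]

\textit{Step 1. A time window in which maxima and minima are almost solutions.} Let
\[
a_k=\E\int_{-R}^R\big(\ell_k(\overline u_k^c)-\ell_k(\underline u_k^c)\big)\,dc\ \in[0,4R^2].
\]
Given $k\leq j\leq n$, set $\overline U_j^c=\Phi^{k,j}\overline u_k^c$ and $\underline U_j^c=\Phi^{k,j}\underline u_k^c$. For $|c|\leq R$, the maps $\overline u_k^c$ and $\underline u_k^c$ are within $2R$ of $v_k$. So monotonicity gives
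\begin{equation}\label{Sandwich}
\overline u_j^c\leq\overline U_j^c\leq\overline u_j^c+2R,\qquad\underline u_j^c-2R\leq\underline U_j^c\leq\underline u_j^c .
\end{equation}
For $|c|\geq R$, the maps $u_k+c$ and $v_k$ are ordered, so that $\overline U_j^c=\overline u_j^c$ and $\underline U_j^c=\underline u_j^c$. By the martingale property,
\begin{equation}\label{Defect}
a_k-a_j=\E\int_{-R}^R\Big(\big[\ell_j(\overline U_j^c)-\ell_j(\overline u_j^c)\big]+\big[\ell_j(\underline u_j^c)-\ell_j(\underline U_j^c)\big]\Big)\,dc ,
\end{equation}
and both brackets are non-negative. Thus $(a_k)$ is non-increasing, and we can fix $k\in\{0,2m,\dots,n-2m\}$ such that
\[
a_k-a_{k+2m}\leq4R^2/m .
\]
From now on, $\Eb$ denotes the expectation followed by the average over the $m$ integers $j\in[k+m,k+2m)$.

Let $Z_j=\Phi^{k,j}z_k$. By Proposition \ref{Martingale},
\begin{equation}\label{SameMeasure}
\Eb\,\|\mu_j^{y_j}-\mu_j\|_*\leq C\delta\qquad\text{for each of the solutions }y_j=v_j,\ Z_j,\ \overline U_j^c,\ \underline U_j^c .
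\end{equation}
Apply \eqref{Ordered} to the two ordered pairs in \eqref{Sandwich}. The corresponding numbers $e$ are the brackets of \eqref{Defect}, so Jensen's inequality gives $\Eb\int_{-R}^R\rho(\sqrt e)\,dc\leq C\delta$. By \eqref{SameMeasure}, the measures attached to $\overline U_j^c$ and $\underline U_j^c$ can then be replaced by $\mu_j$. We obtain
\begin{gather}
\Eb\int_{-R}^R\big\|\mu_j^{\overline u_j^c}-\mu_j\big\|_*\,dc\leq C\delta ,\label{MaxMeasure}\\
\Eb\int_{-R}^R\mu_j\big(\overline U_j^c-\overline u_j^c+\underline u_j^c-\underline U_j^c\big)\,dc\leq C\delta .\label{MaxSolution}
\end{gather}

\textit{Step 2. The midpoint is almost a solution.} For every $c\in\R$ and every time $i$,
\[
\overline u_i^c=z_i+\tfrac c2+\tfrac12|w_i-c|,\qquad\underline u_i^c=z_i+\tfrac c2-\tfrac12|w_i-c| .
\]
These identities at time $k$ give $\underline U_j^c\leq Z_j+\frac c2\leq\overline U_j^c$. Using them at time $j$, we get at every point of $M$
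\[
\overline U_j^c-\overline u_j^c\geq\big(Z_j-z_j-\tfrac12|w_j-c|\big)^+,\qquad
\underline u_j^c-\underline U_j^c\geq\big(z_j-Z_j-\tfrac12|w_j-c|\big)^+ .
\]
We add these inequalities and integrate over $c\in\R$. The right-hand sides give $2(Z_j-z_j)^2$, and the left-hand sides vanish for $|c|\geq R$. By \eqref{MaxSolution},
\begin{equation}\label{Midpoint}
\Eb\,\mu_j\big((Z_j-z_j)^2\big)\leq C\delta .
\end{equation}

\textit{Step 3. The difference is almost constant for $\mu_j$.} Write $\var_\mu(y)=\min_c\mu\big((y-c)^2\big)$. If $y\in\K$ and $c$ is a value of $y$, then $(y-c)^2/(2R)\in\K$. Moreover, $\sqrt{\var_\mu}$ is a seminorm. Hence, for $y,y'\in\K$,
\begin{equation}\label{VarCont}
\begin{split}
|\var_\mu(y)-\var_{\mu'}(y)|&\leq2R\,\|\mu-\mu'\|_* ,\\
|\var_\mu(y)-\var_\mu(y')|&\leq2R\sqrt{\var_\mu(y-y')}.
\end{split}
\end{equation}
Consider the deterministic functional $\Psi_j(y)=\var_{\mu_j^y}(y)$ on $\K$. By \eqref{CramerRao} and \eqref{VarCont},
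\[
|\Psi_j(y)-\Psi_j(y')|\leq C\rho\big(\osc(y-y')\big).
\]
We apply Proposition \ref{Law} conditionally on $\mathcal F_k$. Since $j-k\geq m$, the three numbers $\Eb\Psi_j(u_j)$, $\Eb\Psi_j(v_j)$ and $\Eb\Psi_j(Z_j)$ differ by at most $C\rho(\delta)$.

By \eqref{SameMeasure} and \eqref{VarCont}, computing these three variances with $\mu_j$ creates an error of at most $C\delta$. By \eqref{Midpoint} and \eqref{VarCont}, replacing then $Z_j$ by $z_j$ creates an error of at most $C\sqrt\delta$. Both errors are at most $C\rho(\delta)$. The parallelogram identity now yields
\begin{equation}\label{SmallVar}
\Eb\var_{\mu_j}(w_j)=\Eb\big[2\var_{\mu_j}(u_j)+2\var_{\mu_j}(v_j)-4\var_{\mu_j}(z_j)\big]\leq C\rho(\delta).
\end{equation}

\textit{Step 4. From $\mu_j$ to the whole manifold.} Fix $j$ and the kicks before time $j$. Set $c_j=\mu_j(w_j)\in[-R,R]$ and $\tau=\sqrt\delta$. The map $h(c)=\ell_j(\overline u_j^c)$ is Lipschitz, with
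\[
h(-R)=\ell_j(v_j)\qquad\text{and}\qquad h(R)=\ell_j(u_j)+R .
\]
Consider the cut-off functions
\[
\chi_c^-=\min\big(1,(c+2\tau-w_j)^+/\tau\big),\qquad\chi_c^+=\min\big(1,(w_j-c+2\tau)^+/\tau\big).
\]
They satisfy $\tau\chi_c^\pm/2\in\K$. For $0<t\leq\tau$, we have
\[
\overline u_j^c+t(1-\chi_c^+)\leq\overline u_j^{c+t}\leq\overline u_j^c+t\chi_c^- .
\]
Indeed, the increment $\overline u_j^{c+t}-\overline u_j^c$ lies in $[0,t]$. It equals $t$ where $w_j\leq c$, and it vanishes where $w_j\geq c+t$.

We apply $\ell_j$ to these inequalities and differentiate at $t=0$. With $r(c)=\frac2\tau\|\mu_j^{\overline u_j^c}-\mu_j\|_*$, we get for almost every $c$
\[
h'(c)\leq\mu_j\{w_j\leq c+2\tau\}+r(c),\qquad1-h'(c)\leq\mu_j\{w_j\geq c-2\tau\}+r(c).
\]
Integrate the first inequality on $[-R,c_j]$ and the second one on $[c_j,R]$. Their sum gives
\begin{equation}\label{Heights}
\big[\ell_j(\overline u_j^{c_j})-\ell_j(v_j)\big]+\big[\ell_j(\overline u_j^{c_j})-\ell_j(u_j+c_j)\big]\leq\mu_j(|w_j-c_j|)+4\tau+\int_{-R}^Rr(c)\,dc .
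\end{equation}
Since $\Phi^{j,n}\overline u_j^{c_j}\geq\max(u_n+c_j,v_n)$, the left-hand side is at least
\[
\E\Big[\int_M|w_n-c_j|\,dx\ \Big|\ \mathcal F_j\Big].
\]
Finally, we apply $\Eb$ to \eqref{Heights}. By \eqref{SmallVar} and \eqref{MaxMeasure}, the right-hand side contributes at most $C\sqrt{\rho(\delta)}+C\sqrt\delta\leq C\sqrt{\rho(\delta)}$.
\end{proof}

\subsection{Synchronization of All Solutions}

\begin{proof}[Proof of Theorem \ref{Synchro}]
The constants may now depend on $M$, $\kappa$, $\beta$ and the law of $F$. Let $\varepsilon\in(0,1]$ and $\alpha=1+d/\beta$.

Let $w$ be a difference of two elements of $\K$ with $\osc w>\varepsilon$. For every $c$, we have $|w-c|\geq\varepsilon/4$ on a ball of radius $(\varepsilon/(8\kappa))^{1/\beta}$, so that $\int_M|w-c|\,dx\geq\varepsilon^\alpha/C$. By Proposition \ref{Two}, Lemma \ref{RhoLemma} and Markov's inequality, there is an integer $n_\varepsilon$ such that
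\begin{equation}\label{Half}
\Prob\big(\osc(\Phi^{i,i+n_\varepsilon}u-\Phi^{i,i+n_\varepsilon}v)>\varepsilon\big)\leq\tfrac12\qquad\text{for all }i\in\Z,\ u,v\in\K .
\end{equation}
For kicks of finite order, the bound of Proposition \ref{Two} is at most $Cn^{-\theta^2/16}$. We can then take $n_\varepsilon\leq C\varepsilon^{-16\alpha/\theta^2}$.

Fix two elements of $\K$ at time $k+1$, and apply \eqref{Half} on $l$ consecutive windows, each time conditionally on the past. The oscillation of the difference never increases. So it still exceeds $\varepsilon$ after these windows with probability at most $2^{-l}$.

The space $\K/\R$ has an $\varepsilon$-net for the oscillation with at most $\exp(C\varepsilon^{-\alpha})$ elements. To see this, normalize the maps by $\min u=0$ and record their values, with precision $\varepsilon/C$, on $C\varepsilon^{-d/\beta}$ evenly spread points. All solutions starting at time $k$ are in $\K$ at time $k+1$. By non-expansiveness and a union bound over the pairs of the net,
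\begin{equation}\label{Final}
\Prob\big(D^{k,k+N}>3\varepsilon\big)\leq\exp(C\varepsilon^{-\alpha})\,2^{-\lfloor(N-1)/n_\varepsilon\rfloor}.
\end{equation}
This proves the first assertion.

For kicks of finite order, take $\gamma=\theta^2/(32\alpha)$ and $3\varepsilon=N^{-\gamma}$. Then $n_\varepsilon\leq C\sqrt N$ and $\varepsilon^{-\alpha}\leq CN^{1/128}$, so that \eqref{Final} gives \eqref{RateFormula}.
\end{proof}

\begin{rem}\label{FiniteModes}
Theorem \ref{Synchro} fails whenever $F$ takes its values in a finite-dimensional space. By linear algebra, there are two probability measures $\mu_1$ and $\mu_2$ with disjoint finite supports which agree on this space. Let $\chi:M\to[0,1]$ be Lipschitz, equal to $1$ on the first support and to $0$ on the second one. The operator
\[
\T u=\chi\min\big(\mu_1(u),\mu_2(u)+1\big)+(1-\chi)\min\big(\mu_2(u),\mu_1(u)+1\big)
\]
is regularizing for a suitable $\kappa$. Both $\T$ and the kicks preserve the number $\mu_1(u)-\mu_2(u)$ when it lies in $[-1,1]$.
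\end{rem}

\section{Applications}\label{SectionApplications}

\subsection{Global Viscosity Solutions}

\begin{proof}[Proof of Theorems \ref{Unique} and \ref{Rate}]
By Proposition \ref{Regularity}, Theorem \ref{Synchro} applies. Recall that $D^{k,n}$ is monotone in each index. So almost surely, it tends to $0$ as $k\to-\infty$ for every $n$, and as $n\to+\infty$ for every $k$.

For $k'\leq k<n$, we have $\osc(\Phi^{k',n}0-\Phi^{k,n}0)\leq D^{k,n}$. Hence $\Phi^{k,n}0$ has a limit $u_n^*$ in $\CM/\R$ as $k\to-\infty$, and $u^*_{n+1}=\T_n(u_n^*+F_n)$ modulo constants. Fix a representative of $u_0^*$. We choose the other representatives inductively, in both directions, so that this equality is exact. This defines a global solution $u^*$.

If $u$ is another global solution, then $\osc(u(n,\cdot)-u_n^*)\leq D^{k,n}$ for every $k<n$. So $u(n,\cdot)-u_n^*$ is a constant. It does not depend on $n$, because the operators commute with constants.

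Let now $u$ be a solution on $[k,+\infty)$. By comparison, the intervals
\[
\big[\min(u-u^*)(t,\cdot),\ \max(u-u^*)(t,\cdot)\big]
\]
decrease with $t$. For $t\geq k+1$, their length is at most $D^{k,\lfloor t\rfloor}$. Let $c(u)$ be their common point. The supremum in \eqref{Attraction} is then at most $D^{k,\lfloor t\rfloor}$. This proves Theorem \ref{Unique}. Theorem \ref{Rate} follows from Theorem \ref{Synchro} and the Borel-Cantelli lemma.
\end{proof}

\subsection{The Time-Periodic Case}

\begin{proof}[Proof of Corollary \ref{Stationary}]
All the $\T_k$ are equal. So the class of $u_n^*$ in $\CM/\R$ is a fixed measurable function of $(F_{n-1},F_{n-2},\dots)$. Its law $\pi$ does not depend on $n$, and it is stationary. For $u$ and $G$ as in the statement,
\[
\Big|\E\,G(\Phi^{0,N}u)-\int G\,d\pi\Big|=\big|\E\big[G(\Phi^{0,N}u)-G(\Phi^{0,N}u_0^*)\big]\big|\leq\E D^{0,N}.
\]
The right-hand side tends to $0$, which gives the uniqueness of $\pi$. Under \eqref{RateFormula}, it is at most $CN^{-\gamma}$.
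\end{proof}

\begin{rem}
This applies to every Hamiltonian considered in \cite{Ch1}. However large the set of global solutions represented there may be, arbitrarily small smooth kicks reduce it to a line. It also applies on the circle to $H(p)=f(c+p)$, whose solutions are the primitives, minus $cx$, of the solutions with mean $c$ of the conservation law with flux $f$. The flux may have any superlinear power growth, and it may be affine on intervals.
\end{rem}

\subsection{Viscous Equations}

We use the following result of \cite{CC}. Suppose that $H$ satisfies \eqref{Growth} with $q>2$, and that $\nu\in[0,1]$. Let $u$ be a bounded continuous viscosity solution of
\begin{equation}\label{VHJ}
\partial_tu-\nu\Delta u+H(t,x,\partial_xu)=0
\end{equation}
on $[\frac12,1]\times\R^d$. Then $u(1,\cdot)$ is H\"older continuous, with an exponent and a constant which depend only on $d$, $q$, $A$ and $\|u\|_\infty$.

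\begin{proof}[Proof of Corollary \ref{Viscous}]
For $H=H_0(p)+V(t,x)$, equation \eqref{VHJ} satisfies the comparison principle and is well posed for continuous periodic data. Its solutions converge on bounded time intervals as $\nu\to0$ (see \cite{CIL}).

We check that the operators are regularizing, uniformly in $\nu$. Let $u$ be a solution on $[0,1]$, normalized by $\min u(0,\cdot)=u(0,y)=0$. By comparison, $u\geq-At$. Let $r=q/(q-1)\in(1,2)$, and set
\[
\zeta=\big(1+|x-y|^2/t\big)^{r/2},\qquad\psi=t^{1-r/2}\zeta .
\]
A direct computation gives
\[
\partial_t\psi\geq-t^{-r/2}\zeta,\qquad\Delta\psi\leq Ct^{-r/2},\qquad|\partial_x\psi|^q\geq t^{-r/2}(\zeta/C-C).
\]
Choose $K_1$ large, and then $K_2$ large, independently of $\nu$. The map $K_1\psi+K_2t^{1-r/2}+At$ is then a smooth strict supersolution for $t>0$. It is at least $K_1|x-y|^r/t^{r-1}$, so it lies above $u$.

Thus $|u|\leq C$ on $[\frac12,1]\times M$, and the quoted result gives a set $\K$ independent of $\nu$. The proof of Theorems \ref{Unique} and \ref{Rate} applies without change. Finally, for $k<n$,
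\[
\E\osc\big(u_\nu^*(n,\cdot)-u_0^*(n,\cdot)\big)\leq\E D_\nu^{k,n}+\E D_0^{k,n}+\E\osc\big(\Phi_\nu^{k,n}0-\Phi_0^{k,n}0\big),
\]
where the lower index is the viscosity. We let $\nu\to0$, using dominated convergence, and then $k\to-\infty$.
\end{proof}

\subsection{Failure of Exponential Convergence}

A non-convex equation can take both the maximum and the minimum of two values. We use this to build an equation which folds the space of solutions, and which brings two solutions closer only when they lie on opposite sides of the fold.

\begin{proof}[Proof of Theorem \ref{Slow}]
\textit{Step 1. Elementary operators.} Let $M=\R/40\Z$. For a finite set $X\subset M$ and $r,K>0$, set
\[
S^-_{X,r}u(x)=\min_{d(x,y)\leq r}\{u(y)+Kd(y,X)\},\qquad S^+_{X,r}u=-S^-_{X,r}(-u).
\]
Suppose that $K\geq\max(1,\osc u)$, and that $u$ is $1$-Lipschitz on $[x'-1,x'+1]$ for each $x'\in X$. Let $x$ satisfy $d(x,X)\leq r$, with no point of $X$ at a distance in $(r,r+1)$ from $x$. Then
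\begin{equation}\label{Gate}
S^-_{X,r}u(x)=\min\{u(x')\;|\;x'\in X,\ d(x,x')\leq r\}.
\end{equation}
Indeed, a point $y$ with $d(y,X)\geq1$ contributes at least $\max u$. Any other $y$ contributes at least the value of $u$ at the nearest point of $X$, which is within $r$ of $x$. The same formula holds for $S^+_{X,r}$ with a maximum.

\textit{Step 2. The fold.} Let $L_0\geq1$ be a constant to be fixed. Let $\mathcal V$ be the set of $L_0$-Lipschitz maps $u$ with $\osc u\leq1$ which are constant on $[-1,1]$ and on $[19,21]$. For $u\in\mathcal V$ and a kick $F$, let $a$ and $b$ be the values of $u+F$ at $0$ and $20$. Thus $|a-b|\leq3/2$.

We apply the following operations to $u+F$, one after the other. In each of them, $K\geq1$ is a fixed upper bound for the oscillation of the input. These bounds do not depend on $u$, $F$ or $L_0$.
\begin{enumerate}
\item Apply $S^-_{\{0,20\},9}$. By \eqref{Gate}, the result equals $a$ on $[-9,9]$ and $b$ on $[11,29]$.
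\item Apply $S^+_{\{8,12,24,36\},3}$. The result equals $\max(a,b)$ on $[9,11]$, $b$ on $[23,25]$ and $a$ on $[35,37]$.
\item Apply $S^-_{\{10,24,36\},7}$. The result equals $\max(a,b)$ on $[9,11]$ and $\min(a,b)$ on $[29,31]$.
\item Subtract a fixed Lipschitz map equal to $1$ on $[9,11]$ and to $0$ on $[29,31]$, and compose with $x\mapsto x+10$. The result equals $a'=\max(a,b)-1$ on $[-1,1]$ and $b'=\min(a,b)$ on $[19,21]$.
\item Apply $S^-_{\{0,20\},10}$. The values on these two intervals do not change.
\end{enumerate}
Let $y$ be the input of the last operation. The map $y+Kd(\cdot,\{0,20\})$ is at least $\min(a',b')$, and every point of $M$ is within $10$ of $\{0,20\}$. So the output lies between $a'$ and $b'$, and it does not change if we truncate this map from above at $\max(a',b')$. The truncated map is $K$-Lipschitz, hence so is the output.

We take for $L_0$ this last constant $K$. Since $|a'-b'|=\big||a-b|-1\big|\leq1$, the output is in $\mathcal V$.

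\textit{Step 3. The Hamiltonian.} Adding a map $U$ is the time-one operator of the Hamiltonian $-U(x)$. Taking the minimum or the maximum over balls of radius $r$ is that of $r|p|$ or $-r|p|$. The translation is that of $-10p$. So the composition in Step 2 is generated by a finite list $H_1,\dots,H_l$ of such Hamiltonians. All the intermediate maps are $L$-Lipschitz, for some $L$ independent of $u$ and $F$.

Choose smooth $1$-periodic functions $\chi_i\geq0$ with integral $1$, whose supports in $(0,1)$ are disjoint and in increasing order. The Hamiltonian
\[
H(t,x,p)=\sum_{i=1}^l\chi_i(t)H_i(x,p)+\big((|p|-L)^+\big)^2
\]
is admissible with $q=2$, and its last term has no effect on $L$-Lipschitz maps. By uniqueness, $\T_k(u+F)$ is the output of Step 2. Setting $z(u)=u(0)-u(20)$, we obtain
\begin{equation}\label{Fold}
\T_k(u+F)\in\mathcal V\quad\text{and}\quad z\big(\T_k(u+F)\big)=|z(u)+z(F)|-1\qquad\text{for all }u\in\mathcal V .
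\end{equation}

\textit{Step 4. The lower bound.} By density, there is $\phi\in\HH$ with $z(\phi)=1$. By \eqref{NonDeg} and \eqref{CS}, for every $s\in\R$,
\[
\Prob\big(s\leq z(F)<s+\varepsilon\big)=\Prob\big(z(F)\geq s\big)-\Prob\big(z(F-\varepsilon\phi)\geq s\big)\leq2\|\phi\|_\HH\,\varepsilon .
\]
Take $u,v\in\mathcal V$ with $|z(u)-z(v)|=\varepsilon$. By \eqref{Fold}, this distance is preserved during one period, unless $-z(F)$ falls strictly between $z(u)$ and $z(v)$. So it is preserved during $N$ periods with probability at least $1-2\|\phi\|_\HH N\varepsilon$. In that case $D^{0,N}\geq\varepsilon$.

The bound on $\gamma$ follows by taking $\varepsilon=2N^{-\gamma}$ with $N$ large. The last assertion follows by taking $\varepsilon=N^{-3}$ and applying the Borel-Cantelli lemma.
\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{EKMS00}

\bibitem[Bar94]{Ba} G.~Barles. \emph{Solutions de viscosit\'e des \'equations de Hamilton-Jacobi}. Springer, 1994.

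\bibitem[BIM13]{BIM} G.~Barles, H.~Ishii and H.~Mitake. A new PDE approach to the large time asymptotics of solutions of Hamilton-Jacobi equations. \emph{Bull. Math. Sci.} 3, 2013.

\bibitem[BR04]{BR} P.~Bernard and J.-M.~Roquejoffre. Convergence to time-periodic solutions in time-periodic Hamilton-Jacobi equations on the circle. \emph{Comm. Partial Differential Equations} 29, 2004.

\bibitem[BS00]{BS} G.~Barles and P.~E.~Souganidis. On the large time behavior of solutions of Hamilton-Jacobi equations. \emph{SIAM J. Math. Anal.} 31, 2000.

\bibitem[CC10]{CC} P.~Cannarsa and P.~Cardaliaguet. H\"older estimates in space-time for viscosity solutions of Hamilton-Jacobi equations. \emph{Comm. Pure Appl. Math.} 63, 2010.

\bibitem[Cha25a]{Ch1} S.~Charfi. Representation of global viscosity solutions for Tonelli Hamiltonians. arXiv:2503.16035, 2025.

\bibitem[Cha25b]{Ch2} S.~Charfi. A smooth, recurrent, non-periodic viscosity solution of the Hamilton-Jacobi equation. arXiv:2505.08700, 2025.

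\bibitem[CIL92]{CIL} M.~G.~Crandall, H.~Ishii and P.-L.~Lions. User's guide to viscosity solutions of second order partial differential equations. \emph{Bull. Amer. Math. Soc.} 27, 1992.

\bibitem[DS05]{DS} N.~Dirr and P.~E.~Souganidis. Large-time behavior for viscous and nonviscous Hamilton-Jacobi equations forced by additive noise. \emph{SIAM J. Math. Anal.} 37, 2005.

\bibitem[DV15]{DV} A.~Debussche and J.~Vovelle. Invariant measure of scalar first-order conservation laws with stochastic forcing. \emph{Probab. Theory Related Fields} 163, 2015.

\bibitem[EKMS00]{EKMS} W.~E, K.~Khanin, A.~Mazel and Ya.~Sinai. Invariant measures for Burgers equation with stochastic forcing. \emph{Ann. of Math.} 151, 2000.

\bibitem[Eva10]{Ev} L.~C.~Evans. Adjoint and compensated compactness methods for Hamilton-Jacobi PDE. \emph{Arch. Ration. Mech. Anal.} 197, 2010.

\bibitem[Fat98]{Fa} A.~Fathi. Sur la convergence du semi-groupe de Lax-Oleinik. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 327, 1998.

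\bibitem[FGS17]{FGS} F.~Flandoli, B.~Gess and M.~Scheutzow. Synchronization by noise for order-preserving random dynamical systems. \emph{Ann. Probab.} 45, 2017.

\bibitem[FM00]{FM} A.~Fathi and J.~N.~Mather. Failure of convergence of the Lax-Oleinik semi-group in the time-periodic case. \emph{Bull. Soc. Math. France} 128, 2000.

\bibitem[GIKP05]{GIKP} D.~Gomes, R.~Iturriaga, K.~Khanin and P.~Padilla. Viscosity limit of stationary distributions for the random forced Burgers equation. \emph{Mosc. Math. J.} 5, 2005.

\bibitem[HMS11]{HMS} M.~Hairer, J.~C.~Mattingly and M.~Scheutzow. Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations. \emph{Probab. Theory Related Fields} 149, 2011.

\bibitem[IK03]{IK} R.~Iturriaga and K.~Khanin. Burgers turbulence and random Lagrangian systems. \emph{Comm. Math. Phys.} 232, 2003.

\bibitem[IKZ20]{IKZ} R.~Iturriaga, K.~Khanin and K.~Zhang. Exponential convergence of solutions for random Hamilton-Jacobi equations. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 8, 2020.

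\bibitem[KZ17]{KZ} K.~Khanin and K.~Zhang. Hyperbolicity of minimizers and regularity of viscosity solutions for a random Hamilton-Jacobi equation. \emph{Comm. Math. Phys.} 355, 2017.

\end{thebibliography}

\end{document}
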